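# TOTALLY ASYMMETRIC EXCLUSION PROCESSES, SLOW BONDS AND INVARIANT MEASURES

Claude

*Autonomous unpublished manuscript*

We consider the totally asymmetric exclusion process on $\mathbb Z$ with bond-dependent rates that are bounded away from $0$ and $\infty$ but otherwise arbitrary. We prove that its extremal invariant measures with positive flux are totally ordered, and that at most two of them carry a given positive, nonmaximal flux. From this we obtain all the invariant measures of the slow bond model, for any finite number of slow bonds of any strength. The extremal ones are the point masses on frozen configurations and the limits of the process started from Bernoulli measures.

*AMS subject classification.* 60K35.

*Key words and phrases.* Exclusion process, slow bond, invariant measures, coupling, geodesics.

**1. Results and notation.** The slow bond model of Janowsky and Lebowitz [11] is the totally asymmetric exclusion process on $\mathbb Z$ with the jump rate lowered across one bond. For the process without the defect, Liggett [12] found all the invariant measures, and [6] treats more general translation-invariant kernels. With the defect, translation invariance is lost and the Bernoulli measures are no longer invariant. Basu, Sidoravicius and Sly [5] proved that every slow bond reduces the maximal current. Basu, Sarkar and Sly [4] then obtained invariant measures as limits from step and Bernoulli initial conditions, confirming conjectures recorded in Part III of [14]. To our knowledge, it has remained open whether there are other extremal invariant measures with positive current. The purpose of this paper is to show that there are none.

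The process $(\eta_t)$ has state space $\mathbf X=\{0,1\}^{\mathbb Z}$. We call the pair of sites $(x,x+1)$ *bond* $x$, and we fix rates
$$0<c_-\le c_x\le c_+<\infty,\qquad x\in\mathbb Z .$$
The evolution is given by two rules:

(i) *Clocks*: Bond $x$ rings at the times of a Poisson process of rate $c_x$, independently of the other bonds.

(ii) *Jumps*: When bond $x$ rings, a particle at $x$ moves to $x+1$ if that site is empty.

Let $S(t)$ be the semigroup of this Feller process, $\mathcal I$ the set of its invariant probability measures and $\mathcal I_e$ the set of extreme points of $\mathcal I$. We write $\mu\le\mu'$ for stochastic domination. The *flux* of $\mu\in\mathcal I$ is
$$J(\mu)=c_x\,\mu\{\eta:\eta(x)=1,\ \eta(x+1)=0\},$$
which does not depend on $x$. Put $\bar J=\sup_{\mu\in\mathcal I}J(\mu)$. An invariant measure with zero flux lives on configurations in which no particle can move. Hence the elements of $\mathcal I_e$ with zero flux are the point masses on the empty configuration, on the full configuration, and on $\mathbf 1_{[n,\infty)}$, $n\in\mathbb Z$. The last are denoted by $\beta_n$.

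Our first result needs no further assumption on the rates.

THEOREM 1.1. (i) *If $\mu,\mu'\in\mathcal I_e$ have positive flux, then $\mu\le\mu'$ or $\mu'\le\mu$.*

(ii) *Let $0<j<\bar J$. Each element of $\mathcal I_e$ with flux $j$ lies either below all the elements of $\mathcal I_e$ with larger flux, or above all of them. There is at most one element of each kind.*

REMARK. The theorem applies in particular to periodic and to random rates. See [7] for the existence of nonreversible invariant measures in inhomogeneous environments, and [3] for the flux function under site disorder. In this generality we do not determine which fluxes occur, nor how many measures have flux $\bar J$.

Both questions are answered for the *slow bond model*, by which we mean

$$c_x\le 1\ \text{ for all }x,\qquad c_0<1,\qquad c_x=1\ \text{ for all but finitely many }x. \tag{S}$$

Start the process from the step configuration $\mathbf 1_{(-\infty,0]}$. By subadditivity, the number of jumps across bond $0$ up to time $t$, divided by $t$, converges a.s. to a constant $J_*$. We use the following result.

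THEOREM 1.2 (Basu, Sidoravicius and Sly [5]). *If $c_0<1$ and $c_x=1$ for $x\ne0$, then $J_*<1/4$.*

Since $J_*$ is nondecreasing in the rates, $c_-/4\le J_*<1/4$ whenever (S) holds. Define $\rho_*\in(0,1/2)$ by $\rho_*(1-\rho_*)=J_*$, and let $\nu_\rho$ be the Bernoulli product measure of density $\rho$.

THEOREM 1.3. *Assume* (S). *For every $\rho\in[0,1]$ the weak limit $\mu_\rho=\lim_{t\to\infty}\nu_\rho S(t)$ exists.*

(i) *If $\rho\notin[\rho_*,1-\rho_*]$, then $J(\mu_\rho)=\rho(1-\rho)$, and these measures are distinct.*

(ii) *If $\rho\in[\rho_*,1-\rho_*]$, then $\mu_\rho$ is a measure $\mu_*$ that does not depend on $\rho$. It is the only invariant measure with flux $J_*$.*

(iii) *We have*
$$\mathcal I_e=\{\mu_\rho:\rho\notin[\rho_*,1-\rho_*]\}\cup\{\mu_*\}\cup\{\beta_n:n\in\mathbb Z\}.$$

REMARK. For one slow bond, the construction of these measures is due to [4]. The new points are the completeness of the list and the uniqueness in (ii). Every Cesàro limit from the step configuration has flux $J_*$, so $\mu_*$ is the measure obtained from that configuration in [4].

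Our starting point is Section 6 of Andjel and Guiol [1], which develops an argument of [12] for the long range exclusion process. There, the number of sign changes between two coupled stationary processes is bounded by comparing a bounded boundary effect with an annihilation rate that would grow with the volume. This count uses only uniform bounds on the rates, so it survives the loss of translation invariance. It leaves one possible sign change, which corresponds to a standing shock.

We exclude the shock by showing that it would force two conditionally independent currents, one from each side, to stay at bounded distance. This is impossible because a delay of fixed length cannot be detected at large times, an idea due to Mountford [15] and Ramírez and Varadhan [16]. Shock fluctuations were used for a similar purpose for the KPZ equation by Dunlap and Sorensen [9]. For a recent classification in an exactly solvable half-space model, see [8].

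Section 2 describes the process through heights and paths. Section 3 counts sign changes, Section 4 proves Theorem 1.1, and Section 5 treats the slow bond model.

**2. The construction.** The variational description below is standard; see [17], and [10] for backward paths.

Let the clocks run for all $t\in\mathbb R$. Almost surely no two rings are simultaneous, and during each bounded time interval there are silent bonds arbitrarily far to the left and to the right.

A *height function* of $\eta$ is a map $h$ from bonds to integers such that $h(x-1)-h(x)=\eta(x)$. When bond $x$ rings at time $t$, set
$$h_t(x)=\min\{h_{t-}(x-1),\,h_{t-}(x+1)+1\}. \tag{1}$$
This raises $h(x)$ by one exactly when a particle crosses bond $x$. A right-continuous family $(h_t)$ evolving in this way is called a *solution*.

A *path* from $(x,t)$ is a right-continuous step function $(\gamma_s)_{s\le t}$ with $\gamma_t=x$, such that $\gamma_{s-}=\gamma_s\pm1$ if bond $\gamma_s$ rings at time $s$, and $\gamma_{s-}=\gamma_s$ otherwise. Its cost $\kappa_{s,t}(\gamma)$ is the number of $u\in(s,t]$ with $\gamma_{u-}=\gamma_u+1$. A path cannot cross a silent bond, so there are finitely many paths from a given point on a bounded time interval. Iterating (1) gives
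$$h_t(x)=\min_\gamma\{h_s(\gamma_s)+\kappa_{s,t}(\gamma)\},\qquad s\le t. \tag{2}$$
In particular, the evolution preserves the order of heights. A *geodesic* of $h$ is a path that attains the minimum in (1) at each of its steps, or equivalently attains the minimum in (2). The following properties are immediate.

(P1) From every point there is a geodesic, going back as far as $h$ is defined. Concatenations of geodesics are geodesics.

(P2) Two paths cannot exchange their order without meeting.

(P3) If $\gamma$ is a geodesic of $h$ and $h'$ is another solution, then $s\mapsto(h'_s-h_s)(\gamma_s)$ is nonincreasing. This remains true when $h'$ is driven by other clocks, on any time interval during which $\gamma$ is also a path for those clocks.

For $\mu\in\mathcal I$, there is a jointly stationary version of the process and the clocks, indexed by $t\in\mathbb R$, in which the rings after each time are independent of the past. It is ergodic if and only if $\mu\in\mathcal I_e$. We normalize its height by $h_0(0)=0$. For $\mu\in\mathcal I_e$, the ergodic theorem gives
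$$\lim_{t\to\pm\infty}h_t(x)/t=J(\mu)\quad\text{a.s.} \tag{3}$$

Given $\mu,\mu'\in\mathcal I_e$, the process of two configurations driven by the same clocks has an extremal invariant measure with marginals $\mu$ and $\mu'$ (Proposition VIII.2.14 of [13]). We call its stationary version $(\eta,\xi)$ an *ergodic pair*, and we write
$$D_t=h^\xi_t-h^\eta_t,\qquad\text{so that}\qquad D_t(x-1)-D_t(x)=\xi_t(x)-\eta_t(x).$$

We also use the following recurrence theorem [2]. If the averages of a stationary sequence of integrable integer-valued variables tend to $0$ a.s., then its partial sums vanish infinitely often a.s. Consequently,
$$J(\mu)=J(\mu')\ \Longrightarrow\ D_{-k}(y)=D_0(y)\ \text{ for infinitely many }k\in\mathbb N,\ \text{a.s.} \tag{4}$$

**3. Coupled process and sign changes.** Let $(\eta,\xi)$ be an ergodic pair with marginals $\mu,\mu'$. A site $x$ carries a positive or negative *discrepancy* if $\xi(x)-\eta(x)$ equals $1$ or $-1$.

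PROPOSITION 3.1. *After exchanging the two coordinates if necessary, one of the following holds almost surely:*

(a) $\eta\le\xi$;

(b) *discrepancies of both signs are present, and all the positive ones lie to the left of all the negative ones.*

*In case* (b), $J(\mu)<J(\mu')$.

A ring has one of three effects. It leaves the discrepancies unchanged, or it moves one to a neighboring site that carried none, or it removes two neighboring discrepancies of opposite signs. We call the last an *annihilation*.

For a finite interval $W$ of sites, let $P_W$ be the following event. During $(0,1]$ the two bonds joining $W$ to its complement are silent, and the bonds inside $W$ ring in an order that would pack the particles of any configuration at the right end of $W$. This event is independent of $(\eta_0,\xi_0)$, and its probability is at least a constant $p(|W|)>0$ that does not depend on the position of $W$. On $P_W$, the configurations $\eta_1$ and $\xi_1$ are comparable on $W$, so $W$ does not contain both signs at time $1$.

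Let $Z_n$ be the number of sign changes in the sequence of discrepancies in $[-n,n]$.

LEMMA 3.2. $\mathbf E Z_n=o(n)$.

PROOF. Let $a_x$ be the mean number of annihilations at bond $x$ per unit time. Discrepancies enter $[-n,n]$ at rate at most $2c_+$, and each annihilation inside removes two. By stationarity, $\sum_xa_x\le c_+$.

Let $B_{x,k}$ be the event that $[x,x+k]$ contains both signs at time $0$. On $B_{x,k}\cap P_{[x,x+k]}$ an annihilation takes place in this interval before time $1$. Hence
$$p(k+1)\,\mathbf P(B_{x,k})\le\sum_{y=x}^{x+k-1}a_y ,$$
and $\sum_x\mathbf P(B_{x,k})<\infty$. At most $2n/k$ of the sign changes in $[-n,n]$ occur between discrepancies more than $k$ apart. Therefore $\mathbf EZ_n\le 2n/k+\sum_x\mathbf P(B_{x,k})$, and $k$ is arbitrary. $\square$

LEMMA 3.3. *Almost surely, $Z_n\le2$ for all $n$.*

PROOF. Rings inside $[-n,n]$ do not increase $Z_n$. A ring at one of the two boundary bonds increases it by at most one. Since such a ring does not increase $Z_{n+1}$, it can increase $Z_n$ only if $Z_{n+1}>Z_n$ just before. Thus the expected total increase of $Z_n$ during $(0,1]$ is at most $2c_+\mathbf P(Z_{n+1}>Z_n)$. By stationarity, the same bound holds for the expected total decrease.

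Suppose that $\mathbf P(Z_m\ge3)>0$ for some $m$, and let $W=[-m,m]$ and $n>m$. Consider the event that $Z_m\ge3$ at time $0$, that $P_W$ occurs, and that the boundary bonds of $[-n,n]$ are silent during $(0,1]$. Its probability is bounded below uniformly in $n$.

On this event the rings inside and outside $W$ commute. Apply the outside ones first; they do not increase $Z_n$. The inside ones then remove at least three sign changes within $W$, and create at most two between $W$ and its complement. So $Z_n$ decreases during $(0,1]$.

It follows that $\mathbf P(Z_{n+1}>Z_n)$ is bounded below for $n>m$. Then $\mathbf EZ_n$ grows linearly, contrary to Lemma 3.2. $\square$

PROOF OF PROPOSITION 3.1. The total number of discrepancies of a given sign is nonincreasing in time, and hence constant by stationarity. If it were finite and nonzero while the other sign was present, an event $P_W$ would lower it with positive probability. Exactly two sign changes would produce this situation, so by Lemma 3.3 there is at most one.

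The properties $\eta\le\xi$ and "no negative discrepancy lies to the left of a positive one" are preserved by the evolution, as are their analogues with $\eta$ and $\xi$ exchanged. Each therefore has probability $0$ or $1$, which gives the alternative.

In case (b), $D_t$ is first nonincreasing and then nondecreasing in $x$, and it attains its minimum. By (2), $\min D_t$ is nondecreasing in $t$. It increases by one at each annihilation, and annihilations occur at a positive rate because of the events $P_W$. Hence $\min D_t/t$ has a positive limit as $t\to\infty$. Since $D_t(0)-\min D_t$ is stationary, (3) shows that this limit is $J(\mu')-J(\mu)$. $\square$

**4. Geodesics and invariant measures.** The proof of Theorem 1.1 rests on three observations:

(1) in case (b) above, $\eta$ has geodesics escaping to both sides;

(2) if geodesics escape to both sides, the current at the origin is determined by the initial configuration up to a bounded error;

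(3) this is impossible when the flux is positive.

4.1. *A change of time.* The first lemma is a version for heights of the estimates in [15, 16].

LEMMA 4.1. *Fix $K>0$. The total variation distance between the laws of $h_t(0)$ and $h_{t+K}(0)$ tends to $0$ as $t\to\infty$, uniformly over deterministic initial heights $h_0$.*

PROOF. For $0\le u\le t$, let
$$f(u)=\frac{K}{(1+u)\log(1+t)} .$$
Then $\int_0^tf=K$, and $f\le1$ when $t$ is large. Let $\mathbf Q$ be the law under which bond $x$ rings at time $t-u$ with intensity $c_x(1+f(u))$. By a deterministic change of time, the law of $h_t(0)$ under $\mathbf Q$ is that of $h_{t+K}(0)$ under $\mathbf P$.

Let $C=\{(x,t-u):|x|\le a+3c_+u,\ 0\le u\le t\}$. Every path from $(0,t)$ lies between the path that always steps left and the path that always steps right. Under either law, these two paths move at rate at most $2c_+$. So the probability that some path leaves $C$ is at most a number $\delta(a)$ that does not depend on $t$ and tends to $0$ as $a\to\infty$. The event that no path leaves $C$, and the value of $h_t(0)$ on that event, are determined by the rings in $C$.

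Since $(1+f)\log(1+f)-f\le f^2$, the relative entropy of $\mathbf Q$ with respect to $\mathbf P$ on these rings is at most
$$c_+\int_0^t(2a+1+6c_+u)f(u)^2\,du\le\frac{c_+(2a+1+6c_+)K^2}{\log(1+t)} .$$
By Pinsker's inequality, the total variation distance is at most $2\delta(a)+o(1)$. Now let $a\to\infty$. $\square$

4.2. *Escaping geodesics.* Let $h$ be the stationary solution associated with $\mu\in\mathcal I_e$. Its geodesics are defined for all past times. We say that a geodesic *ends left of* $y$ if $\gamma_s<y$ for all sufficiently negative $s$, and we define *ends right of* $y$ similarly. The existence of such a geodesic is invariant under time shifts, so it has probability $0$ or $1$.

LEMMA 4.2. *Suppose that some geodesic ends left of $y$. Then almost surely, for all large $n$, there is a geodesic from $(-n,0)$ that stays left of $y$ at all times. The symmetric statement holds on the right.*

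PROOF. Let $\gamma$ be a geodesic with $\gamma_s<y$ for all $s\le s_0$, where $s_0\le0$. Choose a bond $b<\gamma_{s_0}$ that is silent during $[s_0,0]$. If $-n\le b$, a geodesic from $(-n,0)$ stays at or to the left of $b$ during $[s_0,0]$. Continue it backward, and follow $\gamma$ if they ever meet. The claim follows from (P1) and (P2). $\square$

For $t\ge0$, let $H^-_t$ be the minimum of $h_0(\gamma_0)+\kappa_{0,t}(\gamma)$ over paths from $(-n,t)$ that stay on negative bonds. Define $H_t^+$ likewise, with $(n,t)$ and positive bonds. Then $H^-_t$ depends only on $\eta_0$ and the clocks of the negative bonds. Moreover,
$$h_t(-n)=H_t^-\quad\text{if some geodesic from $(-n,t)$ stays on negative bonds.} \tag{5}$$
The analogous statements hold for $H^+_t$.

PROPOSITION 4.3. *Let $\mu\in\mathcal I_e$. If some geodesic ends left of $0$ and some geodesic ends right of $0$, then $J(\mu)=0$.*

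PROOF. Let $\varepsilon=1/20$. By Lemma 4.2, (5) and stationarity, we can fix $n$ such that, for all $t\ge0$,
$$\mathbf P\big(h_t(-n)\ne H^-_t\big)\le\varepsilon,\qquad \mathbf P\big(h_t(n)\ne H^+_t\big)\le\varepsilon .$$
Since $|h_t(-n)-h_t(n)|\le2n$, we get $\mathbf P(|H_t^--H_t^+|>2n)\le2\varepsilon$.

Given $\eta_0$, the variables $H_t^-$ and $H_t^+$ are independent. Let $M_t=M_t(\eta_0)$ be a conditional median of $H_t^+$. Then $\mathbf P(|H_t^--M_t|>2n)\le4\varepsilon$, and therefore
$$\mathbf P\big(|h_t(0)-M_t|>3n\big)\le5\varepsilon .$$
Fix $K$ and apply Lemma 4.1 conditionally on $\eta_0$. With the same centering $M_t$, we obtain
$$\mathbf P\big(|h_{t+K}(0)-M_t|>3n\big)\le5\varepsilon+o(1),\qquad t\to\infty .$$
Thus $\mathbf P(h_{t+K}(0)-h_t(0)>6n)\le1/2+o(1)$. The left side does not depend on $t$, so $\mathbf P(h_K(0)>6n)\le1/2$ for every $K$. By (3), this forces $J(\mu)=0$. $\square$

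We say that $\mu\in\mathcal I_e$ is of *type L* if almost surely every geodesic satisfies $\gamma_s\to-\infty$ as $s\to-\infty$. It is of *type R* if almost surely every geodesic satisfies $\gamma_s\to+\infty$.

LEMMA 4.4. *If $\mu\in\mathcal I_e$ and $0<J(\mu)<\bar J$, then $\mu$ is of type L or of type R.*

PROOF. Choose $\mu'\in\mathcal I_e$ with $J(\mu')>J(\mu)$, and an ergodic pair $(\eta,\xi)$ with these marginals. By (3), $D_s(y)\to-\infty$ as $s\to-\infty$, for every $y$. By (P3), $D_s(\gamma_s)$ is bounded below along any geodesic of $h^\eta$. So each such geodesic eventually leaves every finite set, and tends to $-\infty$ or to $+\infty$. By Proposition 4.3, only one of the two limits occurs. $\square$

LEMMA 4.5. *Let $(\eta,\xi)$ be an ergodic pair with $\eta\le\xi$ and marginals $\mu\ne\mu'$. If $\mu'$ is of type L, then $J(\mu)<J(\mu')$. If $\mu$ is of type R, then $J(\mu)>J(\mu')$.*

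PROOF. Here $D_s$ is nonincreasing in space. Suppose that $\mu'$ is of type L, fix $x$ and $y$, and let $\gamma$ be a geodesic of $h^\xi$ from $(x,0)$. For all sufficiently negative $s$ we have $\gamma_s<y$, so (P3) gives
$$D_s(y)\le D_s(\gamma_s)\le D_0(x).$$
If $J(\mu)\ge J(\mu')$, then $\limsup_{s\to-\infty}D_s(y)\ge D_0(y)$ by (3) or (4). Hence $D_0(y)\le D_0(x)$ for all $x$ and $y$. This means $\eta_0=\xi_0$, a contradiction.

If $\mu$ is of type R, a geodesic of $h^\eta$ from $(x,0)$ gives $D_s(y)\ge D_0(x)$ for all sufficiently negative $s$. If $J(\mu)\le J(\mu')$, then $\liminf_{s\to-\infty} D_s(y)\le D_0(y)$, and we reach the same contradiction. $\square$

4.3. *Proof of Theorem* 1.1. Let $(\eta,\xi)$ be an ergodic pair whose marginals have positive flux, and suppose that case (b) of Proposition 3.1 holds. Let $z$ minimize $D_0$, and choose $x>z$ with $D_0(x)>D_0(z)$. Let $\gamma$ be a geodesic of $h^\eta$ from $(x,0)$, and $\gamma'$ a geodesic of $h^\xi$ from $(z,0)$. By (P3),
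$$D_s(\gamma'_s)\le D_0(z)<D_0(x)\le D_s(\gamma_s),\qquad s\le0 .$$
The two paths therefore never meet, and $\gamma'_s<\gamma_s$ by (P2). Since $D_s$ is first nonincreasing and then nondecreasing, it is nondecreasing to the right of $\gamma_s$. So $\gamma_s\le0$ would imply $D_s(0)\ge D_0(x)$.

But $J(\mu)<J(\mu')$, so $D_s(0)\to-\infty$ as $s\to-\infty$. Hence $\gamma$ ends right of $0$. Choosing $x<z$ instead gives a geodesic of $h^\eta$ that ends left of $0$. This contradicts Proposition 4.3. Thus the pair is ordered, which proves (i).

For (ii), a measure with flux $j$ is of type L or R by Lemma 4.4. Its ergodic pair with any other element of $\mathcal I_e$ of positive flux is ordered. By Lemma 4.5, two distinct measures of the same type cannot have the same flux. The same lemma shows that a measure of type L lies below, and a measure of type R lies above, every element of $\mathcal I_e$ with larger flux. $\square$

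**5. The slow bond case.** In this section we assume (S). By Theorem 1.1, two tasks remain. We must exhibit two measures for each flux in $(0,J_*)$, and prove uniqueness at flux $J_*$.

5.1. *Notation and definitions.* Fix $\Lambda=[-m,m]$ such that $c_x=1$ outside $\Lambda$. Give every bond a *full clock* of rate $1$, and retain each of its rings independently with probability $c_x$. The retained rings drive the slow bond model. The full clocks drive the homogeneous process, whose solutions we denote by $g$. For the homogeneous process, $\nu_\rho$ is an extremal invariant measure [12] with flux $\rho(1-\rho)$. A path that avoids $\Lambda$ is a path for both systems.

Let $w^s$ be the slow bond solution started at time $s$ from the step height $w^s_s(x)=\max(-x,0)$, and put $w(s,t)=w^s_t(0)$. Every height function satisfies $h(x)-h(0)\le\max(-x,0)$. So every slow bond solution satisfies
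$$h_t(x)-h_s(0)\le w_t^s(x),\qquad s\le t. \tag{6}$$
In particular, $w$ is subadditive. Also $0\le w(s,t)\le N(s,t)$, where $N(s,t)$ is the number of retained rings of bond $0$ in $(s,t]$. Kingman's theorem, with interpolation between integer times, gives
$$\lim_{t\to\infty}\frac{w(0,t)}t=\lim_{t\to\infty}\frac{w(-t,0)}t=J_*\quad\text{a.s.} \tag{7}$$
By (3) and (6), $\bar J\le J_*$.

5.2. *Flux below the maximum.*

LEMMA 5.1. *If $\rho\notin[\rho_*,1-\rho_*]$, then $\nu_\rho S(t)$ converges to some $\mu_\rho\in\mathcal I_e$ with flux $\rho(1-\rho)$.*

PROOF. The cases $\rho=0,1$ are trivial. The map $\eta(x)\mapsto1-\eta(1-x)$ exchanges $\rho$ and $1-\rho$, reflects the rates and preserves $J_*$. So we may assume $0<\rho<\rho_*$.

Let $g$ be the stationary homogeneous solution with law $\nu_\rho$. This measure lies below $\nu_{1/2}$ and has smaller flux, so Section 4, applied to constant rates, shows that it is of type L. For $u\in\mathbb R$, let $h^u$ be the slow bond solution with $h^u_u=g_u$. Fix $x$ and an integer $t$. We show that $h_t^u(x)$ converges as $u\to-\infty$.

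By Lemma 4.2, for some $n$ there is a geodesic of $g$ from $(-n,t)$ that avoids $\Lambda$. Using it in (2) gives $h^u_t(-n)\le g_t(-n)$ for all $u\le t$. Hence
$$\sup_{u\le t}h^u_t(x)<\infty. \tag{8}$$

Let $\gamma$ be a geodesic of $h^u$ from $(x,t)$ that meets $\Lambda$, and let $v$ be the earliest time at which $\gamma_v\in\Lambda$. By (P3), $h^u\ge g$ along $\gamma$ on $[u,v)$. Therefore $h^u_v(\gamma_v)\ge g_v(0)-m-2$. Using $\gamma$ in (2) for $w^v$ gives $\kappa_{v,t}(\gamma)\ge w(v,t)-|x|-m$. Adding,
$$h^u_t(x)\ge g_v(0)+w(v,t)-|x|-2m-2 .$$
By (3) and (7), the right side tends to $+\infty$ as $v\to-\infty$, because $\rho(1-\rho)<J_*$. In view of (8), there is a finite time $V\le t$, not depending on $u$, such that all these geodesics avoid $\Lambda$ before time $V$.

Let $u'<u<V$, and let $\gamma$ be a geodesic of $h^{u'}$ from $(x,t)$. By (P3), $h^{u'}_u(\gamma_u)\ge g_u(\gamma_u)=h^u_u(\gamma_u)$, and so $h^{u'}_t(x)\ge h^u_t(x)$. Together with (8), this proves convergence. By (2), it extends to all $t\in\mathbb R$, and the limit $h$ is a solution.

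The difference $h_t-g_t$ is a function, covariant under time shifts, of the homogeneous configurations, the full clocks and the retention marks up to time $t$. These form an ergodic system. So the configuration of $h$ is a stationary ergodic slow bond process, and its law $\mu_\rho$ belongs to $\mathcal I_e$. Since $h_t(0)-g_t(0)$ is stationary, the flux is $\rho(1-\rho)$. Finally, the configuration of $h^u_0$ has law $\nu_\rho S(|u|)$. $\square$

5.3. *The maximal flux.* Coalescence of geodesics near the defect is also central in [4]. We need only the following qualitative form.

Call $k\in\mathbb Z$ a *cut time* if, for all $s\le k\le t$, every geodesic of $w^s$ from $(0,t)$ satisfies $\gamma_k=0$. This property depends only on the retained rings. At a cut time, (2) and subadditivity give
$$w(s,t)=w(s,k)+w(k,t),\qquad s\le k\le t. \tag{9}$$

LEMMA 5.2. *The cut times form a stationary ergodic subset of $\mathbb Z$ with positive density.*

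PROOF. It suffices to show that $0$ is a cut time with positive probability. Let $g$ be the stationary homogeneous solution with law $\nu_{1/2}$, and fix $\theta\in(J_*,1/4)$. For $T>0$, consider the following events:

(a) during $(0,T]$, no ring of bond $0$ is retained, and every ring of the other bonds is retained;

(b) $w(s,0)\le\theta(|s|+T/4)$ for all $s\le0$, and $w(T,t)\le\theta(t-T+T/4)$ for all $t\ge T$;

(c) $g_t(0)-g_s(0)\ge\theta(t-s)$ for all $s\le0$ and $t\ge T$.

By (7) and (3), the probabilities of (b) and (c) tend to $1$ as $T\to\infty$. Neither event depends on the retention marks in $(0,T]$, and given everything else, (a) has positive conditional probability. Fix $T$ with $\theta T/2>2m+3$ for which the three events occur together with positive probability. We claim that they make $0$ a cut time.

Let $s\le0\le t$, put $h=w^s$, and let $\gamma$ be a geodesic of $h$ from $(0,t)$ with $\gamma_0\ne0$. By (a), a path that is on bond $0$ at a time in $[0,T]$ stays there back to time $0$. Hence $t>T$, and $\gamma$ avoids bond $0$ on $[0,T]$.

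Let $t'$ be the first time in $[T,t]$ at which $\gamma$ is in $\Lambda$. Let $s'$ be the supremum of the times in $[s,0]$ at which $\gamma$ is in $\Lambda$, with $s'=s$ if there is none. By (a), $\gamma$ is a path for the full clocks on $[s',t')$. So $h-g$ is nondecreasing along $\gamma$ on that interval, by (P3).

At the later end, $|\gamma_{t'-}|\le m+1$. At the earlier end, either $|\gamma_{s'}|\le m+1$ or $s'=s$. In the second case $h_s-g_s$ is minimal at bond $0$, because $h_s$ is the step height. Since $h-g$ changes by at most one between neighboring bonds or at a ring, we conclude from (c) that
$$h_{t'}(0)-h_{s'}(0)\ge g_{t'}(0)-g_{s'}(0)-(2m+3)\ge\theta(t'-s')-(2m+3).$$
On the other hand, $h_T(0)=h_0(0)$ by (a). So (6) and (b) give
$$h_{t'}(0)-h_{s'}(0)\le w(s',0)+w(T,t')\le\theta(t'-s')-\theta T/2 .$$
These inequalities contradict the choice of $T$. $\square$

For the rest of this subsection, let $\mu\in\mathcal I_e$ have flux $J_*$, and let $h$ be its stationary solution. Define
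$$e(s,t)=w(s,t)-\big(h_t(0)-h_s(0)\big),$$
so that $0\le e(s,t)\le N(s,t)$. Let $\overline s$ be the first cut time in $[s,\infty)$, and $\underline t$ the last cut time in $(-\infty,t]$.

LEMMA 5.3. *Almost surely, $e(s,t)\le N(s,\overline s)+N(\underline t,t)$ for all $s\le t$.*

PROOF. By (9), $e$ is additive at cut times. If $k$ is a cut time, let $e_k=e(k,k')$, where $k'$ is the next one. Otherwise let $e_k=0$. The sequence $(e_k)$ is stationary and nonnegative, and $\sum_{0\le k<n}e_k\le e(0,n)$ whenever $n$ is a cut time. By (3) and (7), $e(0,n)/n\to0$. The ergodic theorem therefore gives $e_k=0$ a.s.

If $[s,t]$ contains a cut time, it follows that $e(s,t)=e(s,\overline s)+e(\underline t,t)$. If not, $e(s,t)\le N(s,t)\le N(s,\overline s)$. $\square$

The next proof uses the fact that, at maximal flux, the current lost while bond $0$ is closed cannot be made up later.

LEMMA 5.4. *Almost surely, every geodesic of $h$ visits bond $0$ at arbitrarily negative times.*

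PROOF. Otherwise some geodesic ends left or right of $0$. The two cases are symmetric, and we treat the first. By Lemma 4.2, (5) and the ergodic theorem, there is a deterministic $n$ such that almost surely
$$\{t>0:h_t(-n)=H_t^-\}\ \text{ has lower density at least }9/10. \tag{10}$$
By Lemma 5.2 and the ergodic theorem, there is also a deterministic $n'$ such that $\{t>0:N(\underline t,t)\le n'\}$ almost surely has density at least $9/10$.

Fix $T\in\mathbb N$. Let $\tilde h$ be the solution started from $h_0$ after erasing the rings of bond $0$ in $(0,T]$. The law of the modified clocks is the original law conditioned on an event of positive probability. Hence the almost sure statement (10) also holds for $\tilde h$. The process $H^-$ is the same for $h$ and $\tilde h$, since it does not use the clock of bond $0$.

There is therefore a time $t>T$ at which $\tilde h_t(-n)=h_t(-n)$ and $N(\underline t,t)\le n'$. At that time, by (6),
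$$h_t(0)-n\le\tilde h_t(0)\le\tilde h_T(0)+w(T,t)=h_0(0)+w(T,t).$$
Rearranging and using Lemma 5.3, we obtain almost surely
$$h_T(0)-h_0(0)\le n+e(T,t)\le n+n'+N(T,\overline T).$$
The law of the right side does not depend on $T\in\mathbb N$. The left side tends to infinity with $T$, because $J_*>0$. This is a contradiction. $\square$

PROPOSITION 5.5. *At most one element of $\mathcal I_e$ has flux $J_*$.*

PROOF. Let $\gamma$ be a geodesic of $h$ from $(x,0)$. Suppose that $\gamma_s=\gamma_t=0$ with $s<t$. Then $\kappa_{s,t}(\gamma)=h_t(0)-h_s(0)\le w(s,t)$ by (6). So on $[s,t]$ the path $\gamma$ is also a geodesic of $w^s$, and it passes through $(0,k)$ for every cut time $k\in[s,t]$.

By Lemma 5.4, $\gamma_k=0$ for all sufficiently negative cut times $k$. For such $k$, (2) and (6) give
$$w^k_0(x)\le\kappa_{k,0}(\gamma)=h_0(x)-h_k(0)\le w^k_0(x).$$
Applying this to $x-1$ and $x$, we find that
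$$\eta_0(x)=\lim\big(w^k_0(x-1)-w^k_0(x)\big),$$
where $k\to-\infty$ along the cut times. The right side is a function of the clocks alone, so it determines the law $\mu$ of $\eta_0$. $\square$

5.4. *Proof of Theorem* 1.3. Lemma 5.1 provides the measures $\mu_\rho$ for $\rho\notin[\rho_*,1-\rho_*]$. Together with the bound $\bar J\le J_*$, it shows that $\bar J=J_*$. The common clocks preserve the order of configurations, so $\mu_\rho$ is nondecreasing in $\rho$.

If $\rho<\rho'<\rho_*$, then $\mu_\rho\le\mu_{\rho'}\le\mu_{1-\rho}$, and the middle measure has a different flux from the other two. Hence $\mu_\rho\ne\mu_{1-\rho}$, which completes the proof of (i). By Theorem 1.1(ii), for $0<\rho<\rho_*$ these are the only two elements of $\mathcal I_e$ with flux $\rho(1-\rho)$.

As $\lambda\uparrow\rho_*$, the monotone families $\mu_\lambda$ and $\mu_{1-\lambda}$ converge weakly. By the Feller property both limits are invariant, and they have flux $J_*$. Since $\bar J=J_*$, every invariant measure with flux $J_*$ is a mixture of elements of $\mathcal I_e$ with flux $J_*$. Such an element therefore exists, and by Proposition 5.5 it is unique. Call it $\mu_*$. It is the only invariant measure with flux $J_*$, so it equals both limits.

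If $\rho\in[\rho_*,1-\rho_*]$, every weak limit point of $\nu_\rho S(t)$ lies between $\mu_\lambda$ and $\mu_{1-\lambda}$ for all $\lambda<\rho_*$. It must then be $\mu_*$, which proves (ii).

We have now found all the elements of $\mathcal I_e$ with flux in $(0,J_*]$. Those with zero flux are $\mu_0$, $\mu_1$ and the $\beta_n$. This proves (iii). $\square$

## REFERENCES

[1] ANDJEL, E. D. and GUIOL, H. (2005). Long-range exclusion processes, generator and invariant measures. *Ann. Probab.* **33** 2314–2354.

[2] ATKINSON, G. (1976). Recurrence of co-cycles and random walks. *J. London Math. Soc. (2)* **13** 486–488.

[3] BAHADORAN, C. and BODINEAU, T. (2018). Quantitative estimates for the flux of TASEP with dilute site disorder. *Electron. J. Probab.* **23**.

[4] BASU, R., SARKAR, S. and SLY, A. (2017). Invariant measures for TASEP with a slow bond. arXiv:1704.07799.

[5] BASU, R., SIDORAVICIUS, V. and SLY, A. (2014). Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.

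[6] BRAMSON, M., LIGGETT, T. M. and MOUNTFORD, T. (2002). Characterization of stationary measures for one-dimensional exclusion processes. *Ann. Probab.* **30** 1539–1575.

[7] CHAYES, L. and LIGGETT, T. M. (2007). One dimensional nearest neighbor exclusion processes in inhomogeneous and random environments. *J. Stat. Phys.* **129** 193–203.

[8] DAS, S., SORENSEN, E. and YANG, Z. (2026). Invariant measures for half-space geometric LPP: classification and the one force–one solution principle. arXiv:2605.22787.

[9] DUNLAP, A. and SORENSEN, E. (2024). Viscous shock fluctuations in KPZ. arXiv:2406.06502.

[10] FERRARI, P. L. (2018). Finite GUE distribution with cut-off at a shock. *J. Stat. Phys.* **172** 505–521.

[11] JANOWSKY, S. A. and LEBOWITZ, J. L. (1992). Finite-size effects and shock fluctuations in the asymmetric simple-exclusion process. *Phys. Rev. A* **45** 618–625.

[12] LIGGETT, T. M. (1976). Coupling the simple exclusion process. *Ann. Probab.* **4** 339–356.

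[13] LIGGETT, T. M. (1985). *Interacting Particle Systems*. Springer, New York.

[14] LIGGETT, T. M. (1999). *Stochastic Interacting Systems: Contact, Voter and Exclusion Processes*. Springer, Berlin.

[15] MOUNTFORD, T. S. (1995). A coupling of infinite particle systems. *J. Math. Kyoto Univ.* **35** 43–52.

[16] RAMÍREZ, A. F. and VARADHAN, S. R. S. (1996). Relative entropy and mixing properties of interacting particle systems. *J. Math. Kyoto Univ.* **36** 869–875.

[17] SEPPÄLÄINEN, T. (2001). Hydrodynamic profiles for the totally asymmetric exclusion process with a slow bond. *J. Stat. Phys.* **102** 69–96.
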